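\documentclass[a4paper,12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\lie}{\mathfrak}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\gev}{\mathfrak{g}^{\mathrm{ev}}}
\newcommand{\godd}{\mathfrak{g}^{\mathrm{odd}}}
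\newcommand{\dbar}{\bar{\partial}}
\newcommand{\rSp}{\mathrm{Sp}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Components of spaces of representations\\ over real curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the connected components of the space of representations of
the orbifold fundamental group of a compact hyperbolic Klein surface in a
simple real Lie group. The surface may be non-orientable and may have
mirror boundary, and the group may be disconnected. Three small surfaces
with boundary are only partly covered. Mirrors sharpen the Milnor--Wood
inequality, and at the new bound there are non-maximal components which
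are not determined by their topological type. For a closed surface of
Euler characteristic $2-k$, Gothen's count of maximal components for
$\rSp(4,\R)$ becomes $3\cdot2^k+k-4$ if $k$ is even and $2^k+k-3$ if $k$
is odd.
\end{abstract}

\section{Introduction}

Let $S$ be a compact connected surface, orientable or not, with
$\nu=-\chi(S)>0$, and regard its boundary circles as mirrors. Thus
$S=X/\sigma$, where $X$ is a compact Riemann surface and $\sigma$ is an
antiholomorphic involution, whose fixed circles are called \emph{ovals}.
If $S$ is closed and orientable, $X$ consists of two copies of $S$.
Otherwise $X$ is a real curve of genus $\nu+1$. Let $\Gamma$ be the
orbifold fundamental group of $S$. Let $G$ be a Lie group with simple Lie
algebra $\g_\R$, finitely many components and linear identity component.
We study the connected components of the space
\[
  \cM_G=\Hom(\Gamma,G)^+/G
\]
of conjugacy classes of reductive representations.

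Most earlier work concerns closed orientable surfaces of genus $g$. After
Goldman \cite{goldman} and Hitchin \cite{hitchin,hitchinlie}, Gothen
\cite{gothen} treated $\rSp(4,\R)$ and $\SU(2,2)$ for zero and maximal
Toledo invariant, and found $3\cdot2^{2g}+2g-4$ maximal components for the
first group. Later results cover the other Toledo invariants for
$\rSp(4,\R)$ \cite{gm}, the maximal one for $\rSp(2n,\R)$ \cite{ggm}, and
the groups $\mathrm{U}(p,q)$ \cite{bgg,bggh} and $\SO(p,q)$, $2<p\le q$
\cite{collier,sopq}. Bradlow, Collier, Garc\'{\i}a-Prada, Gothen and
Oliveira \cite{cayley} obtained all the known special components, the
\emph{Cayley components}, from \emph{magical} nilpotent elements. They
conjectured that the remaining non-maximal components are determined by
topological type. For non-orientable surfaces, components were counted for
compact connected groups by Ho and Liu \cite{holiu}, for
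$\mathrm{PGL}(2,\R)$ by Palesi \cite{palesi}, and for the isometry group
of hyperbolic $3$-space by Dur\'an Batalla \cite{duran}. For Hitchin
components in the presence of mirrors see \cite{als}, and for real loci of
moduli of Higgs vector bundles see \cite{ss}.

Let $H\subset G$ be a maximal compact subgroup. The topological type of a
representation is a $\sigma$-equivariant $H$-bundle $P$ on $X$, so that
$\cM_G$ is a union of open and closed subspaces $\cM(P)$. If $\g_\R$ is
Hermitian, of real rank $r$, then $P$ has a Toledo number $\tau\ge0$; in
all other cases we put $\tau=0$. In tube type there is a second number
$b$, which counts the ovals on which a certain line bundle is
non-orientable. Finally, $P$ may carry \emph{special fields}
(Definition~\ref{def:special}). These are either magical at every point,
or are \emph{folded}, which means that they degenerate once on certain
ovals. They are only required to be smooth, so listing them is a problem
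in topology. Our main result is the following.

\begin{thm*}
Suppose that $S$ has fewer than $2\nu$ boundary circles. The connected
components of $\cM(P)$ are the following, and they are all distinct.
\begin{enumerate}
\item One ordinary component, present exactly when $\tau=0$, or $\g_\R$ is
Hermitian of non-tube type and $\tau\le r\nu$, or $\g_\R$ is of tube type
and $\tau<r\nu-b/2$.
\item One component for each special field on $P$, up to homotopy and
automorphisms of $P$.
\end{enumerate}
\end{thm*}

The hypothesis excludes three surfaces: the spheres with three and four
holes, and the projective plane with two holes. For these the theorem
still holds, with one reservation. In tube type, when $b\ge2\nu$ and
$\tau=r\nu-b/2>0$, we prove that the list is exhaustive but not that its
members are distinct.

If $S$ is closed there are no folded fields, and the conclusion of the
conjecture of \cite{cayley} holds, without orientability of $S$ or
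connectedness of $G$. With mirrors it fails. In tube type a non-zero
Toledo number satisfies $\tau\le r\nu-b/2$, and at this bound a
non-maximal bundle can carry several components
(Remark~\ref{rem:exotic}).

To compare with \cite{gothen}, let $S$ be closed. Let $G$ be $\rSp(4,\R)$
extended by the anti-symplectic matrices, or $\SU(2,2)$ extended by
complex conjugation. Let $\cM_d$ consist of the representations with
$\tau=2d$ which send precisely the orientation preserving loops to the
identity component. For orientable $S$ and $d>0$ these are Gothen's
spaces.

\begin{cor*}
Let $S$ be closed with $\chi(S)=2-k<0$. Then $\cM_d$ is non-empty and
connected for each integer $0\le d<k-2$. The number of components of
$\cM_{k-2}$ is $2^k$ for $\SU(2,2)$, and for $\rSp(4,\R)$ it is
\[
 3\cdot2^k+k-4\quad(k\text{ even}),\qquad 2^k+k-3\quad(k\text{ odd}).
\]
\end{cor*}

For orientable $S$, the count $2^{2g}$ for $\SU(2,2)$ is in \cite{bggmax};
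it corrects the connectedness statement in \cite{gothen}.

We use Hitchin's method of minimizing the norm of the Higgs field. The
criterion for minima in Lemma~\ref{lem:iso} goes back, at stable points,
to \cite{bgg}. We prove it at singular real points and solve it by Lie
theory. To connect the minima we estimate the codimension of the unstable
strata, as Atiyah--Bott \cite{ab} and Ho--Liu \cite{holiu} did for
bundles. On a real curve, strata of codimension one can disconnect, and we
need a topological analysis of the zeros of the discriminant of the Higgs
field. Components are separated by the Cayley correspondence of
\cite{cayley}.

Section~\ref{sec:higgs} recalls Higgs bundles and gives the codimension
estimate. Section~\ref{sec:mw} defines the invariants.
Section~\ref{sec:minima} finds the minima, and Section~\ref{sec:count}
proves the theorem and the corollary.

\section{Higgs bundles and the topology of moduli spaces}
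\label{sec:higgs}

In this section $\g_\R$ need only be semisimple, and it may be compact.

\subsection{Higgs bundles on real curves}

Give $X$ its hyperbolic metric and let $K$ be the canonical bundle. A
vector bundle on $X$ is \emph{real} if it carries an antilinear involution
covering $\sigma$; invariant sections, subbundles and gauge
transformations are also called real. Degrees are taken over all of $X$.
Thus $\deg K=2\nu$ and $\chi(F)=\deg F-\nu\rk F$.

Let $\g=\h\oplus\m$ be the complexified Cartan decomposition, with
involution $\theta$. A bar denotes conjugation with respect to $\g_\R$. We
use the same letters for the bundles associated to $P$, which are real
under $s\mapsto\overline{\sigma^*s}$. A \emph{pair} $(A,\Phi)$ consists of
an invariant connection on $P$ and a real holomorphic section $\Phi$ of
$\m K=\m\otimes K$. It is \emph{semistable} if the Higgs vector bundle
$(\g,\ad\Phi)$ is, and it is a \emph{solution} if $A+\Phi+\bar\Phi$ is
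flat. Let $\cB$ be the space of semistable pairs. We use the following
facts.

\begin{enumerate}
\item[(F1)] $\cM(P)$ is the space of solutions modulo automorphisms of
$P$, and $f=\|\Phi\|^2$ is proper on it \cite{corlette,hitchin}; see also
\cite{hww,bcg}. (A harmonic map equivariant for the orientation preserving
subgroup becomes $\Gamma$-equivariant on taking the midpoint with its
reflection. Properness holds because the energy bounds the Lipschitz
constant.) At a solution, the holomorphic sections of $\g$ commuting with
$\Phi$ are the flat sections. They are $A$-parallel and form a Lie algebra
$\z$ stable under $\theta$, $\sigma^*$ and conjugation \cite{simpson}.

\item[(F2)] The Yang--Mills--Higgs flow of a semistable Higgs vector
bundle $y$ converges to a solution isomorphic to its Jordan--H\"older
graded object $\mathrm{gr}\,y$, and the limit depends continuously on $y$
\cite{wilkin}. By uniqueness the flow respects the bracket, $\theta$ and
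the real structure. So the components of $\cM(P)$ are the path components
of $\cB$ modulo automorphisms of $P$. We extend $f$ continuously to $\cB$
by evaluating it at the limit.

\item[(F3)] The function $f(A,t\Phi)$ of $t>0$ is strictly increasing,
unless $\mathrm{gr}(\g,\ad\Phi)$ is fixed by the $\C^*$-action. A fixed
solution has a parallel Hermitian endomorphism $D$ with
$[D,\ad\Phi]=\ad\Phi$ \cite{hitchin,simpson}.

\item[(F4)] Near a polystable Higgs vector bundle $x$, the moduli space is
the invariant theory quotient of the Kuranishi space by $\mathrm{Aut}(x)$
\cite{fan}. Hence, if $y_s=x+su+O(s^2)$ are Higgs bundles with
$\mathrm{gr}\,y_s\cong x$ for small $s>0$, then $0$ lies in the closure of
the $\mathrm{Aut}(x)$-orbit of $[u]\in\HH^1(\End x)$.
\end{enumerate}

\subsection{Gradings}

Let $\xi$ be a real section of $\h$, semisimple with constant real
eigenvalues, and let $\h_k,\m_k$ be its eigenbundles. A pair is
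\emph{graded} by $\xi$ if $\dbar_A\xi=0$ and $[\xi,\Phi]=\Phi$. Its
deformation complex is then the sum of the complexes
\[
  C_k\colon\ \h_k\xrightarrow{\ \ad\Phi\ }\m_{k+1}K .
\]
For any such complex, $\HH^2=H^1(\coker)$ and there is an exact sequence
\begin{equation}\label{eq:hyper}
  0\to H^1(\ker)\to\HH^1\to H^0(\coker)\to0 .
\end{equation}
Write $R$ for the cokernel modulo torsion.

\begin{lemma}\label{lem:chi}
For a semistable pair, $\chi(\ker)<0$ unless $\ker=0$, and $\chi(R)>0$
unless $R=0$.
\end{lemma}

\begin{proof}
Both $\ker$ and $R^*K$ are subbundles of $\g\cong\g^*$ killed by $\Phi$.
Their degrees are therefore at most zero, and $\chi(R)=-\chi(R^*K)$.
\end{proof}

Graded deformations are governed by $C_0$. If $\HH^2(C_0)=0$, Kuranishi
theory gives a complete holomorphic family over a ball
$T\subset\HH^1(C_0)$, with everywhere surjective Kodaira--Spencer map. Its
real points $T^\R$ give all nearby graded pairs, up to real gauge
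transformations near the identity.

The group with Lie algebra $\h_0$ has finitely many orbits in $\m_1$
\cite{vinberg}. So $\Phi$ stays locally in one orbit wherever the rank of
$C_0$ is constant. Consequently:
\begin{equation}\label{eq:rank}
\parbox{0.82\textwidth}{in a family in which the generic rank of $C_0$ is
constant, the Kodaira--Spencer classes map to zero in $H^0(R)$.}
\end{equation}
Let $\cQ(\xi)$ be the space of pairs graded by $\xi$, semistable or not,
for which $C_0$ is generically surjective. On it $\HH^2(C_0)=0$.

\subsection{Unstable strata}

Let $y\in\cQ(\xi)$ be unstable. The Harder--Narasimhan filtration of
$(\g,\ad\Phi)$ is real. It is preserved by $\theta$ and $\xi$, because
these only rescale $\Phi$. Its part $\q$ of non-negative slope is a bundle
of proper parabolic subalgebras containing $\Phi$, whose nilradical
$\lie u$ is the part of positive slope \cite{dp}. The quotient
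$\lie l=\q/\lie u$ is semistable of degree zero. For each of these
subquotients $\lie r$ of $\g$, let $C(\lie r)$ be the corresponding
subquotient of $C_0$. We call $C(\g/\q)$ the \emph{normal map} of $y$. Its
cokernel is torsion. We call $y$ a \emph{barrier} if the normal map is
injective with cokernel of length one.

\begin{prop}\label{prop:hn}
Let $\cU\subset\cQ(\xi)$ be open, path connected and without barriers.
Either $\cU\cap\cB$ is path connected and dense in $\cU$, or it is empty
and some pair in $\cU$ has bijective normal map.
\end{prop}

\begin{proof}
It suffices to prove the alternative on each small ball $T^\R$.

Suppose that the normal map is bijective at some $y\in T^\R$. This map is
the derivative of the condition $\Phi\in\q$ as $\q$ varies among graded
parabolics. By the implicit function theorem, applied fibrewise, $\q$
deforms holomorphically to all nearby points of $T$. These are unstable,
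since $\deg\lie u>0$. The unstable locus is analytic, so it is all of $T$.

Suppose now that no normal map on $T^\R$ is bijective. A non-zero kernel
of a normal map has negative degree, so its $h^1$ is at least $1+\nu$.
Since there are no barriers, \eqref{eq:hyper} gives $h^1(C(\g/\q))\ge2$ at
every unstable $y\in T^\R$.

Partition the unstable locus of $T$ into countably many submanifolds, along
each of which $\q$ varies holomorphically and $C(\lie l)$ has constant
generic rank. Let $T'$ be the one through $y$, and let $R$ be the cokernel
of $C(\lie l)$ modulo torsion. The slopes of $\g/\q=\lie u^*$ are
negative, so $\HH^0(C(\g/\q))=0=\HH^2(C(\lie u))$. Hence
$\HH^1(C(\q))\to H^0(R)$ is onto, and
\[
0\to\HH^1(C(\q))\to\HH^1(C_0)\to\HH^1(C(\g/\q))\to H^1(R)\to0
\]
is exact. By \eqref{eq:rank} for $\lie l$, the tangent space of $T'$ maps
into the kernel of $\HH^1(C(\q))\to H^0(R)$. Lemma~\ref{lem:chi} for
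$\lie l$ now gives
\[
 \operatorname{codim}T'\ge h^1(C(\g/\q))+\chi(R)\ge2 .
\]
So the unstable part of $T^\R$ is closed and is covered by countably many
submanifolds of codimension at least two. Its complement is dense and path
connected.
\end{proof}

\section{Milnor--Wood inequalities and special fields}
\label{sec:mw}

\subsection{Hermitian groups}

If $\g_\R$ is Hermitian, then $\m=\m^+\oplus\m^-$, and a central element
$Z\in\h$ acts by $\pm1$ on $\m^\pm$. Suppose that the summands define real
subbundles on $X$. We label them so that $\deg\m^+\le0$ and put
\[
 \tau=-\deg(\m^+)/h^\vee,
\]
where $h^\vee$ is the dual Coxeter number of $\g$. Otherwise we put
$\tau=0$. For a semistable pair, the Milnor--Wood inequality of
\cite{bgr}, applied on a finite cover of $X$, reads
\begin{equation}\label{eq:mw}
 \tau\le\nu\rk\Phi^+\le r\nu .
\end{equation}
Here $\rk\Phi^+$ is the generic Jordan rank of the component of $\Phi$ in
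$\m^+$.

Let $\Omega\subset\m^+$ be the open orbit, which consists of the elements
of rank $r$. We recall its structure \cite{loos}. In non-tube type its
complement has codimension $q-p+1$ for $\lie{su}(p,q)$, $p<q$, and $3$ or
$5$ in the other cases. In tube type $\Omega=\{\Delta\ne0\}$, where the
determinant $\Delta$ has degree $r$. The complement of
$Y=\{d\Delta\neq0\}$ has codimension at least three. The derived group
$H'$ of the identity component of $H^\C$ is transitive on each fibre of
$\Delta\colon Y\to\C$. The fibre $\Omega_1=\Delta^{-1}(1)$ retracts to one
of
\[
 \SU(n)/\SO(n),\quad \SU(n),\quad \SU(2n)/\rSp(n),\quad
 S^{n-1}\ (n\ge4),\quad E_6/F_4 .
\]
So $\Omega_1$ is simply connected, and $\pi_2(\Omega_1)=0$ unless
$\g_\R=\lie{sp}(2n,\R)$ with $n\ge2$.

For a real line bundle $\Lambda$, let $b(\Lambda)$ be the number of ovals
on which its real part is non-orientable. Every real section vanishes
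somewhere on each of these, and $\deg\Lambda\equiv b(\Lambda)\bmod2$. A
smooth real section is \emph{folded} if $b(\Lambda)>0$ and its zeros
consist of one point on each of these ovals, transverse and of index $+1$.
This forces $\deg\Lambda=b(\Lambda)$.

In tube type, $\Delta$ maps $\m^+K$ to a real line bundle $\Lambda$. We
put $b=b(\Lambda)$. Since $\dim\m^+=rh^\vee/2$,
\begin{equation}\label{eq:deg}
 \deg\Lambda=2(r\nu-\tau).
\end{equation}

\subsection{Special fields}

Complete a non-zero nilpotent $e\in\m$ to an $\lie{sl}_2$-triple
$(e,h,e^-)$ with $h\in\h$ and $e^-\in\m$. Then $e$ is \emph{magical} if
its centralizer in $\h$ equals the centralizer $\lie c$ of the triple in
$\g$. In that case $e$ determines the triple, and the eigenvalues of
$\ad h$ are even. By \cite[Theorem~C]{cayley} and the classification
behind it, the types of magical elements, up to automorphisms, are as
follows.
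\begin{itemize}
\item \emph{Principal}: $\g_\R$ is split, $e$ is regular and $\lie c=0$.
\item \emph{Hermitian}: $\g_\R$ is of tube type and $e\in\Omega$.
\item \emph{Orthogonal}: $\g_\R=\lie{so}(p,q)$ with $3\le p<q$, the Jordan
type is $(2p-1,1,\dots,1)$, and $\lie c=\lie{so}_{q-p+1}$.
\item \emph{Quaternionic}: $\g_\R$ is the quaternionic form of $F_4$,
$E_6$, $E_7$ or $E_8$, and $e$ is regular in the subalgebra of type $G_2$
which centralizes $\lie c$.
\end{itemize}
Each $\g_\R$ has at most one non-principal type. The algebra $\lie c$ is
semisimple, except for the Jordan type $(2p-1,1,1)$ in $\lie{so}(p,p+1)$,
$p\ge2$. This includes $\lie{sp}(4,\R)=\lie{so}(2,3)$.

A \emph{magical field} is a smooth real section $e$ of $\m K$ which is
everywhere magical, of one type. In the case of Jordan type $(2p-1,1,1)$,
the standard representation splits into the long block and an orthogonal
bundle $W_0$ of rank two. Let $\ell$ be the line of lowest $h$-weight in
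the long block. We call $e$ \emph{unbalanced} if $W_0=L\oplus L^{-1}$ with
$L$ real, isotropic and of positive degree. We then put
\[
 \Lambda_e=\Hom(L,\ell)K\subset\m K,\qquad \deg\Lambda_e=2p\nu-\deg L .
\]
All other magical fields are called \emph{balanced}.

\begin{defn}\label{def:special}
A \emph{special field} on $P$ is one of the following.
\begin{enumerate}
\item[(a)] A magical field $e$ which is balanced, or is unbalanced with
$\deg\Lambda_e>b(\Lambda_e)$.
\item[(b)] In tube type with $\tau>0$, a smooth real section $\Phi$ of
$\m^+K$ such that $\Delta(\Phi)$ is folded.
\item[(c)] An unbalanced magical field $e$, together with a folded section
$\beta$ of $\Lambda_e$.
\end{enumerate}
Homotopies are taken within each kind and type.
\end{defn}

In kind (b) we have $\tau=r\nu-b/2$. If $\g_\R$ is Hermitian and $P$ has a
magical field, then $\g_\R$ is of tube type and $\tau=r\nu$. For a
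principal field in $\lie{sp}(2n,\R)$ this holds because exactly one of its
two components is invertible.

\section{Minima of $f$}
\label{sec:minima}

Fix a path component of $\cB$. By (F1) it contains solutions which
minimize $f$ on it. Among these choose $x=(A,\Phi)$ with $\dim\z$ minimal.

\begin{lemma}\label{lem:abelian}
The algebra $\z$ is abelian.
\end{lemma}

\begin{proof}
The space $\z\cap\h$ is spanned by elements with $\bar\zeta=\zeta$ and
$\sigma^*\zeta=\pm\zeta$. Given one, choose an $\R$-valued harmonic form
$a\ne0$ with $\sigma^*a=\pm a$. Then $(A+ta\zeta,\Phi)$ is a path of
solutions on which $f$ is constant. Along it, each eigenbundle of
$\ad\zeta$ with non-zero eigenvalue is twisted by a non-constant family of
characters, and so has no flat sections for generic $t$. For such $t$ the
algebra $\z$ is replaced by the centralizer of $\zeta$ in $\z$. By
minimality, $\z\cap\h$ is central in $\z$. Then $[\z\cap\m,\z\cap\m]$ lies
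in $\z\cap\h$ and is orthogonal to it, so it vanishes.
\end{proof}

\begin{lemma}\label{lem:iso}
The pair $x$ has a parallel grading for which $C_k$ is an isomorphism for
all $k>0$. Moreover $\HH^2(C_k)=0$ for $k\ne-1$, for every parallel
grading.
\end{lemma}

\begin{proof}
Let $\Xi$ be the affine space of parallel Hermitian sections $\xi$ of
$\h$, real or not, with $[\xi,\Phi]=\Phi$. By (F3) the minimum $x$ is
fixed, and projecting $D$ to $\ad\h$ shows that $\Xi\ne\emptyset$. A
parallel grading normalizes $\z$. It therefore centralizes $\z$, which is
abelian and non-degenerate for the Killing form. So the elements of $\Xi$
commute. Also $\HH^2(C_k)=(\z\cap\m_{-k-1})^*$ vanishes for $k\ne-1$.

The harmonic space $\HH^1$ splits into joint eigenspaces for $\Xi$. On
these the index $k$ is given by affine functions $\lambda_j$ on $\Xi$. The
function $\max_j\lambda_j$ is convex and invariant under the real
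structure. We claim that it is non-positive somewhere, and hence at a real
$\xi$.

If not, it attains a minimum $\kappa>0$ at a real $\xi$. There is then a
convex combination $\sum a_j\,d\lambda_j=0$ over the indices with
$\lambda_j(\xi)=\kappa$, and we may take it invariant. Choose harmonic
eigenvectors with $\|u_j\|^2=a_j$ and $u=\sum u_j$ real. The moment map of
$\z\cap\h$ vanishes at $u$. So does the moment map of the automorphism
group of the Higgs vector bundle $(\g,\ad\Phi)$, because $[u,u^*]$ takes
values in $\h$. By the Kempf--Ness theorem, the orbit of $u\neq0$ is
closed.

Since $\HH^2(C_{j\kappa})=0$ for $j\ge1$, we can solve $\dbar\Phi=0$ order
by order. This gives real pairs $y_s=x+su+s^2u^{(2)}+\cdots$, a finite sum
with $u^{(j)}$ of index $j\kappa$. For $s>0$, the pair $y_s$ is gauge
equivalent to $y_1$ with its Higgs field multiplied by $s^{-1/\kappa}$. So
all $y_s$ are semistable and, by (F3), $f(y_s)$ is non-increasing. It is
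constant, because $x$ is a minimum. Hence $\mathrm{gr}\,y_s$ does not
depend on $s>0$, and by continuity it is isomorphic to $x$. This
contradicts (F4) and proves the claim.

We thus have a real $\xi$ with $\HH^1(C_k)=0$ for all $k>0$. By
\eqref{eq:hyper} and Lemma~\ref{lem:chi}, these $C_k$ have neither kernel
nor cokernel.
\end{proof}

The next lemma concerns a single fibre.

\begin{lemma}\label{lem:lie}
Let $\xi\in\h$ be semisimple with real eigenvalues, and let
$0\ne e\in\m_1$. Suppose that $\ad e\colon\h_k\to\m_{k+1}$ is bijective
for all $k>0$. Then $e$ is magical, or $\g_\R$ is Hermitian and
$e\in\m^\pm$.
\end{lemma}

\begin{proof}
If $\g_\R$ had a complex structure $J$, then $\ad e$ would kill
$Je\in\h_1$. So $\g$ is simple. Choose a triple with $h\in\h_0$ and
$e^-\in\m_{-1}$. It commutes with $\zeta=\xi-h/2$. Decompose $\g$ into
\emph{strings}, that is, $\theta$-stable irreducible $\lie{sl}_2$-modules
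on which $\zeta$ is a scalar. Write $n$ for the highest weight of a string
and $z$ for the scalar. The hypothesis says that $z\le-n/2$ if the top
vector is in $\h$, and that $z\le n/2+1$ if the bottom vector is in $\m$.
Applying this to the dual string as well, we find:
\begin{enumerate}
\item[(S1)] if $n$ is even and the top is in $\h$, then $n=z=0$;
\item[(S2)] if $n=0$, then $|z|\le1$;
\item[(S3)] if $n$ is odd, then $z\ge n/2$ when the top is in $\m$, and
$z\le-n/2$ when it is in $\h$.
\end{enumerate}

Write $\g=\gev\oplus\godd$ according to the parity of $n$. Let
$\lie c\subset\h$ and $\lie v\subset\m$ be the sums of the trivial
strings. Then $\zeta$ is central in $\lie c$. An element of $\lie v$ takes
tops to tops, exchanges $\h$ and $\m$, and changes $z$ by at most one. So
it kills all strings with $n\ge2$. Hence $\lie i=\lie v+[\lie v,\lie v]$
is an ideal of $\gev$ which commutes with $e$. If $\godd=0$, then
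$\lie i=0$ and $e$ is magical.

Assume $\godd\ne0$. Then $(\g,\gev)$ is an inner symmetric pair and
$\gev=[\godd,\godd]$. The $\gev$-module $\godd$ is faithful. It is an
irreducible module $W$ if $\gev$ is semisimple, and is $W\oplus W^*$ with
$W$ irreducible if $\gev$ has a centre.

\emph{Step 1: all odd strings have $n=1$.} Suppose that one has $n\ge3$.
Then $\lie i$ has invariants in $\godd$, so it acts trivially, and
$\lie i=0$. By (S1), $\theta$ now preserves every $\lie{sl}_2$-submodule
of $\gev$ and fixes the centre. So $\theta$ preserves $W$ and each simple
ideal, and each component of $e$ is zero or magical.

Only one component is non-zero. Otherwise the triple is a sum of two
commuting triples, in complementary ideals. We can then choose an
eigenvector $w\in W$ of $\theta$ and $\zeta$ which is highest for both,
with weights $n_1,n_2>0$. The vector $n_2e_1^-w-n_1e_2^-w$ is another top,
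with the same $z$ and the opposite sign of $\theta$. This contradicts
(S3).

So $e$ is magical in a simple ideal $\lie a$, and $W$ is a multiple of an
irreducible $\lie a$-module $W_1$. This module is isomorphic to its twist
by $\theta$. The weights of $h$ on it are odd and are not all $\pm1$; in
particular $\dim W_1$ is even. If $\gev$ is semisimple, then $\zeta\ne0$
lies in the centre of $\lie c\cap\lie a$, so $\lie a$ has real form
$\lie{so}(p,p+1)$ with $p\ge2$. The list of inner symmetric pairs leaves
the following cases.
\begin{itemize}
\item $\lie a=\lie{sl}_a$ and $W_1=\C^a$. Then $\theta$ is inner on
$\lie a$, so $e$ has Hermitian type, with weights $\pm1$.
\item $\lie a=\lie{sl}_a$ and $W_1=S^2\C^a$ or $\Lambda^2\C^a$. The
weights on $\C^a$ all have one parity, so those on $W_1$ are even.
\item $\lie a=\lie{so}_a$ with $a\ge10$, and $W_1=\C^a$. The weights are
$\pm1$ for $\lie{so}^*(a)$ and even for $\lie{so}(p,q)$.
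\item $\lie a$ has real form $\lie{so}(p,q)$, $p\le q$, and $W_1$ is a
spin or half-spin module. Here $(p,q)=(2,3)$ or $(4,5)$, or else $p+q=8$
or $10$. (For $\lie{so}_8$ we use triality; the vector module has even
weights.) Invariance of a half-spin module under $\theta$ makes $p$ even.
So $p=2$ or $4$, and the weights are $\pm1$ or $\pm1\pm2\pm3$.
\end{itemize}
Each case is a contradiction.

\emph{Step 2: a central element.} Let $\g^{1}$ and $\g^{-1}$ be the sums
of the odd strings with top in $\m$ and in $\h$, respectively. They are
isotropic and dual to each other. Put $\g^{\pm2}=[\g^{\pm1},\g^{\pm1}]$
and $\g^0=[\g^1,\g^{-1}]$. By the Clebsch--Gordan rule and (S1),
$\g^{\pm2}\subset\lie v$, while $\g^0$ consists of trivial strings in $\h$
and strings with $n=2$. Taking account of the sign of $z$, we get
$\g=\bigoplus\g^j$.

Since $\g^0\perp\g^{\pm2}$, we have $[\g^0,\g^{\pm1}]\subset\g^{\pm1}$. By
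(S3), $[\g^{\pm2},\g^{\mp1}]\subset\g^{\pm1}$ and
$[\g^{\pm2},\g^{\pm1}]=0$. As $\g^{\pm1}$ generate $\g$, we have a
grading, defined by some $\delta\in\g$. String by string, $(h+\delta)/2$
acts by zero on $\h$ and by $\pm1$ on $\m$, and $e$ is an eigenvector.
\end{proof}

\begin{prop}\label{prop:minima}
Every path component of $\cB$ contains a pair of one of these forms.
\begin{enumerate}
\item[(i)] $\Phi=0$, and $\tau=0$.
\item[(ii)] The pair lies in $\cQ(Z)$, and $\tau>0$.
\item[(iii)] $\Phi$ is a balanced magical field.
\item[(iv)] $\Phi=e+\beta$, where $e$ is a holomorphic unbalanced magical
field and $0\ne\beta\in H^0(\Lambda_e)$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $x$ and $\xi$ as above. If $\Phi=0$, then $A$ is flat and we have
(i).

Suppose that $\Phi\ne0$ lies in one of the summands $\m^\pm$ on an open
set, and hence everywhere. This singles out a real subbundle, whose degree
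is a negative multiple of $\|\Phi\|^2$ by the Chern--Weil formula. So
$\tau>0$, and $x$ is graded by $Z$. For this grading $\HH^2(C_0)=0$, by
Lemma~\ref{lem:iso}. Move to a nearby point of $T^\R$ at which the generic
rank of $C_0$ takes its largest value on $T$. There $H^0(R)=0$, by
\eqref{eq:hyper} and \eqref{eq:rank}. Lemma~\ref{lem:chi} gives $R=0$,
which is (ii).

In the remaining case $\xi$ is not central in $\h$. So $\h_k\ne0$ for some
$k>0$, and $\Phi$ vanishes nowhere. Apply Lemma~\ref{lem:lie} at every
point.

Suppose first that $\g_\R\ne\lie{so}(p,p+1)$. Wherever $\Phi$ is magical,
$\lie c$ has no centre, so $\xi=h/2$ and $\xi$ determines the type. If
$\g_\R$ is Hermitian, it must be $\lie{sp}(2n,\R)$ with $n\ge3$ and $\xi$
principal. The top eigenvalues of $\xi$ on the two summands $\m^\pm$ are
then $2n-1$ and $2n-3$. Both exceed $1$, so surjectivity of the $C_k$
excludes values of $\Phi$ in $\m^\pm$. Thus (iii) holds.

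Let $\g_\R=\lie{so}(p,p+1)$. If $\Phi$ is nowhere principal, then $p\ge3$
and $\Phi$ is a magical field. It is balanced, because $L$ would be
invariant. Otherwise $\xi$ is principal, and the standard representation
is a chain of real line bundles $L_{-p}\to\dots\to L_p$. Only the two
outermost maps can have zeros. For $p\ge3$ this follows from the possible
Jordan types. For $p=2$ it holds because $C_2$ is the inner map. Let
$\beta$ be the outer map and $e=\Phi-\beta$. The line $L_p$ is invariant
and is not a direct summand, so $L=L_{-p}$ has positive degree. This is
(iv).
\end{proof}

\section{Connected components}
\label{sec:count}

\subsection{Zero Toledo number and non-tube type}

\begin{prop}\label{prop:zero}
If $\tau=0$, the semistable pairs with $\Phi=0$ form a non-empty path
connected set. The same holds for any compact group with semisimple Lie
algebra.
\end{prop}

\begin{proof}
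Apply Proposition~\ref{prop:hn} to the affine space $\cQ(0)$. The normal
map has zero target, so there are no barriers. If it were bijective, then
$\h\subset\q$. This forces $\q=\h+\m^\pm$, where $\m^\pm=\lie u$ is real
and of positive degree, contrary to $\tau=0$.
\end{proof}

Now let $\tau>0$ and $\cQ=\cQ(Z)$. The same argument shows that
$\h\not\subset\q$ for an unstable pair in $\cQ$: otherwise $\Phi\in\q$
would give $\lie u=\m^+$. Hence:
\begin{equation}\label{eq:stab}
\parbox{0.82\textwidth}{if the normal map is injective, then at a generic
point $\q\cap\h$ is a proper parabolic subalgebra of $\h$ containing the
stabilizer of $\Phi$.}
\end{equation}

Call a smooth real section $\Phi$ of $\m^+K$ \emph{regular} if, in
non-tube type, it takes values in $\Omega$, and if, in tube type, all
zeros of $\Delta(\Phi)$ are transverse of index $+1$. Let
$\cQ^\circ\subset\cQ$ be the open set of pairs with regular field.

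\begin{lemma}\label{lem:regular}
The set $\cQ^\circ$ is dense in $\cQ$. Its path components correspond to
the homotopy classes of regular fields.
\end{lemma}

\begin{proof}
The cokernel of $C_0$ is torsion, so $\HH^1(C_0)$ maps onto the sum of its
fibres. The universal field over $T^\R$ is therefore transverse to all
orbits, both along the ovals and off them. Density follows from Sard's
theorem.

Given $\Phi$, the equation $\dbar_A\Phi=0$ is affine in $A$. By partitions
of unity and averaging over $\sigma$, it can be solved in families as soon
as it can be solved locally. This is possible where $\Phi\in\Omega$. In
tube type, choose a section $c(s)=v_0+sv_1$ of $\Delta\colon Y\to\C$, with
$v_1$ of rank one. Locally, any field in $Y$ has the form
\begin{equation}\label{eq:local}
 \Phi=g\cdot c(s),\qquad g\text{ with values in }H',\quad s=\Delta(\Phi).
\end{equation}
So the equation is solvable whenever $s$ is a holomorphic function times a
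smooth unit. Near a transverse zero of index $+1$ we achieve this, in
families, by deforming $s$ linearly to the complex linear part of its
derivative.
\end{proof}

\begin{prop}\label{prop:nontube}
In non-tube type with $0<\tau\le r\nu$, the set $\cQ\cap\cB$ is non-empty
and maps to a single component of $\cM(P)$.
\end{prop}

\begin{proof}
By transversality, regular fields exist. They are all homotopic if the
complement of $\Omega$ has codimension at least three. For
$\lie{su}(p,p+1)$, polar decomposition retracts $\Omega$ to the isometric
embeddings $\C^p\to\C^{p+1}$, on which $\SU(p+1)$ acts simply
transitively. So in all cases the automorphisms of $P$ permute the
components of $\cQ^\circ$ transitively. There are no barriers in
$\cQ^\circ$. It remains to exclude a bijective normal map.

Let $v\in\Omega$, and write $\h(j)$, $\m^+(j)$ for the weight spaces of
its triple. Then $\m^+=\m^+(1)\oplus\m^+(2)$. The dimensions $n_1,n_2$ of
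the summands satisfy $n_1=\dim\h(-1)$ and $n_1+2n_2=rh^\vee$. The element
$v$ is an injection $\C^p\to\C^q$, a two-form of corank one, or a generic
half-spinor of $\lie{so}_{10}$, with stabilizer
$\lie{spin}_7\ltimes\C^8$. By inspection, the only proper parabolic of
$\h$ containing its stabilizer is $\h(0)+\h(1)$.

If the normal map is bijective, then \eqref{eq:stab} and a dimension count
give $\q\cap\m^+=\m^+(2)$. This bundle has degree $-2\nu n_2$, because
$(\ad\Phi)^2$ identifies its dual with $\m^+(2)K^2$. Put
$F=\m^+/\m^+(2)$. The image of $\h+\m^+$ in $\g/\q$ is invariant and
isomorphic to $FK\oplus F$. Its degree is negative, so $\deg F<-\nu n_1$.
Adding, we obtain $\tau>r\nu$, a contradiction.
\end{proof}

\subsection{Tube type}

By the zeros of $\Phi$ we now mean those of $\Delta(\Phi)$. A regular
field is \emph{reduced} if it has at most one zero on each oval, hence $b$
zeros on $\partial S$ in all. Its \emph{boundary class} is the homotopy
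class of its restriction to $\partial S$, among sections with transverse
zeros. Such homotopies extend to homotopies of regular fields.

\begin{lemma}\label{lem:tube}
If $\deg\Lambda\ge b$, then reduced fields exist, with any prescribed
boundary class. If $\deg\Lambda>b$, then reduced fields with the same
boundary class are homotopic, and $\cQ$ is path connected.
\end{lemma}

The proof does not use $\tau>0$. In rank one it therefore applies to any
real line bundle, with a variable holomorphic structure and a non-zero
holomorphic section.

\begin{proof}
\emph{Step 1: the interior.} Let $\Z_w$ be the orientation system of $S$.
Prescribe a field near $\partial S$ and near $(\deg\Lambda-b)/2$ interior
zeros. Since $\Delta$ identifies $\pi_1(\Omega)$ with $\Z$, the only
obstruction to extending it lies in $H^2(S,\partial S;\Z_w)=\Z$. It
vanishes by the count of zeros.

Let $\Phi_0,\Phi_1$ be reduced fields with the same boundary class and at
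least one interior zero. After a homotopy they agree near $\partial S$ and
near their zeros. The unit $\Delta(\Phi_1)/\Delta(\Phi_0)$ has a class in
$H^1(S,\partial S;\Z_w)=H_1(S;\Z)$. \emph{Dragging} an interior zero round
a loop changes this class by the class of the loop. So we may assume that
it vanishes, and then that $\Delta(\Phi_0)=\Delta(\Phi_1)$. By
\eqref{eq:local} we may also keep the fields equal near the zeros.
Elsewhere they are sections of a bundle with fibre $\Omega_1$. The only
remaining obstruction lies in a quotient of $\pi_2(\Omega_1)$.

For $\lie{sp}(2n,\R)$ we remove it by \emph{twisting}. Near a zero arrange
that $\Phi=\diag(1,\dots,1,s)$, with $s=z/|z|$ on a small annulus. Let
$R_t$ be the rotation of the last two coordinates. Apply $R_{t\rho(|z|)}$
for $0\le t\le\pi$, where $\rho$ falls from $1$ to $0$ across the annulus.
The final field differs from $\Phi$ only on the annulus slit along $z>0$.
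The difference generates $\pi_2(\Omega_1)$, because
$s^{-1/2}R_t\diag(1,s)R_t^{T}$ covers the sphere of symmetric matrices in
$\SU(2)$ once.

\emph{Step 2: chambers and walls.} Let $V$ be the real part of a fibre of
$\m^+K$ on an oval. Call the components of $V\cap\Omega$ \emph{chambers},
and those of $(V\cap Y)\setminus\Omega$ \emph{walls}. Since $V\cap Y$ is
simply connected, they are the vertices and edges of a finite tree. The
monodromy round the oval fixes a vertex if $\Lambda$ is orientable there,
and inverts an edge if it is not. In particular boundary classes exist. We
claim that, for a wall $D$ between chambers $\Omega'$ and $\Omega''$,
\begin{equation}\label{eq:onto}
 \pi_1(D)\to\pi_1(\Omega')\times\pi_1(\Omega'')\quad\text{is onto.}
\end{equation}
We use the list of real forms $V$ in \cite{loos}.
\begin{itemize}
\item Quaternionic square or skew-Hermitian matrices have no walls.
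\item The chambers are simply connected for real skew matrices, and for
Hermitian matrices over $\C$, the quaternions or either octonion algebra.
They retract to $\SO(2n)/\mathrm U(n)$, to Grassmannians or to projective
spaces.
\item For $\R^{a,a'}$ the walls retract to $S^{a-1}\times S^{a'-1}$, and
the chambers to the two factors.
\item For real square matrices the wall retracts to the set of pairs
$(g,\varrho)$, with $g\in\SO(n)$ and $\varrho$ a reflection. The two maps
are $g$ and $g\varrho$, and a loop of reflections generates
$\pi_1\Or(n)$.
\item For real symmetric matrices a wall retracts to the set of splittings
$V_+\oplus V_0\oplus V_-$ with $\dim V_0=1$. The two maps record $V_+$ and
$V_-$. Rotating $V_0$ against one of these fixes the other and gives a
generator.
\end{itemize}
This proves \eqref{eq:onto}.

\emph{Step 3: births and deaths.} Suppose that \eqref{eq:local} holds on an
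invariant disc, with $g$ and $c$ real and with $s$ equal to $z^2-t$ times a
unit. Let $t$ change sign, adjusting the unit so that $s$ is unchanged
near the edge of the disc. As in Lemma~\ref{lem:regular}, this gives a
path in $\cQ$. Along it two conjugate zeros become two zeros on the oval
(a \emph{birth}), or conversely (a \emph{death}).

If two consecutive zeros on an oval cross the same wall, \eqref{eq:onto}
lets us bring them into this position and cancel them. The tree is finite,
so such zeros exist on any oval with at least two zeros. Thus every
regular field is joined to a reduced one.

Conversely, an interior zero allows a birth across any wall adjacent to
the current chamber. To see this, arrange $\Phi=c(s)$ near a point of the
oval, with $c(0)$ on that wall, and join the point to the zero by an arc.
The stabilizer of $c(1)$ in $H'$ is connected, since $\Omega_1$ is simply
connected. So \eqref{eq:local} can be achieved along the whole arc.

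By \eqref{eq:onto}, moving the value at a zero round its wall changes the
homotopy classes of the two adjacent arcs arbitrarily. So a section over
an oval with two or three zeros is determined, up to homotopy, by its path
in the tree. Hence one birth and one death connect any two boundary
classes in the same chamber, in two adjacent chambers fixed by the
monodromy, or crossing the inverted wall. The fixed chambers form a
subtree, so all boundary classes are connected. Step~1 and
Lemma~\ref{lem:regular} finish the proof.
\end{proof}

\begin{prop}\label{prop:tube}
Let $\g_\R$ be of tube type and $\tau>0$.
\begin{enumerate}
\item If $\deg\Lambda>b$, then $\cQ\cap\cB$ is non-empty and maps to a
single component of $\cM(P)$.
\item If $\deg\Lambda=b>0$, then the path components of $\cQ\cap\cB$
correspond to the homotopy classes of special fields of kind (b).
\end{enumerate}
\end{prop}

\begin{proof}
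In case 2, every non-zero real holomorphic section of $\Lambda$ is folded,
so $\cQ=\cQ^\circ$. The generic stabilizers are
$\lie{so}_n\subset\lie{sl}_n$, the diagonal
$\lie{sl}_n\subset\lie{sl}_n\oplus\lie{sl}_n$,
$\lie{sp}_{2n}\subset\lie{sl}_{2n}$, $\lie{so}_{n-1}\subset\lie{so}_n$ and
$\lie f_4\subset\lie e_6$. They lie in no proper parabolic unless
$\g_\R=\lie{so}(2,3)$. In all other cases the result follows from
\eqref{eq:stab}, Proposition~\ref{prop:hn} and the last two lemmas.

Let $\g_\R=\lie{so}(2,3)$. Then $\m^+K=W\otimes M$, where $W$ is a real
orthogonal bundle of rank three and $\Lambda=M^2$. In particular $b=0$. If
the normal map is injective, then $\q\cap\h$ is the stabilizer of a real
isotropic line $\ell_1\subset W$ with $\Phi\perp\ell_1$. The degree of
$\lie u$ is $3\deg\ell_1$ or $3\deg\ell_1-\tau$, so $\deg\ell_1>0$. Call a
pair \emph{bad} if it has such a line; this is a closed condition. The
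normal map is the component $\gamma$ of $\Phi$ in
$(\ell_1^\perp/\ell_1)M\cong M$, and $\Delta(\Phi)=\gamma^2$. So it is
never bijective, and barriers require $\deg M=1$.

Assume therefore that $\deg M=1$ and that bad pairs exist. It suffices to
join all regular fields, up to real gauge transformations, by births and
deaths which avoid the bad pairs. Note the following properties.
\begin{itemize}
\item $M$ is non-orientable on exactly one oval $O_1$, and a bad pair has
a double zero on $O_1$. Births and deaths on other ovals are harmless.
\item On every oval, $V$ is the space of real symmetric $2\times2$
matrices, and a bad field is nowhere definite.
\item At a bad birth or death, $\Phi^\perp$ has degree $-1$ and contains
two isotropic lines, which meet once. So $\deg\ell_1+\deg\ell_2=-2$. We
can avoid badness if we can change $\deg\ell_1$ by an arbitrary even
number. The line $\ell_1$ identifies $\Omega_1$ up to homotopy with the
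conic of isotropic lines, so inserting a generator of $\pi_2(\Omega_1)$
changes $\deg\ell_1$ by $\pm2$.
\end{itemize}

A bad death contracts an arc on which $\Phi$ is definite. Twisting at one
end of this arc is a real homotopy, which leaves the arc unchanged and
inserts a generator. So every regular field is joined to a reduced one
without meeting bad pairs. It remains to change the boundary class on
$O_1$ at will.

Suppose that the monodromy of $O_1$ fixes the two definite chambers. From
an indefinite class we reach either definite class by a birth, followed by
a death which contracts the indefinite arc. This death is not bad. If
there is a second oval, insert there a real map $S^2\to\Omega_1$ of
suitable degree before the birth. This only changes the boundary class on
the second oval, and it makes the birth harmless. If $O_1$ is the only
oval, then $S$ is not planar, and we drag the zero round a non-separating
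loop. After this $\Delta(\Phi)$ has no real square root in $M$ outside a
collar, and a birth in the collar is harmless.

Suppose that the monodromy exchanges the definite chambers. Up to homotopy
it is $v\mapsto-v$ or $v\mapsto-ava$, with $a=\diag(1,-1)$. Since the
identity component of $G$ is linear, the group bundle with fibre
$\mathrm{GL}(2,\C)$ acts by gauge transformations. Any real section of it
over $O_1$ extends with support in a collar, because its determinant has
winding number zero. In the first case the boundary classes are winding
numbers in $\frac12+\Z$. A loop of rotations adds $2$, and $a$ changes the
sign. In the second case there are two classes, which $a$ exchanges. In
both cases the action is transitive.
\end{proof}

\subsection{Magical fields}

The orbit of a magical element has a reductive stabilizer. Mostow's
fibration retracts it canonically to the compact orbit on which
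$(e,[e,\bar e],\bar e)$ is a triple. So, after a homotopy, the form
$e+\bar e$ of a magical field embeds each tangent plane isometrically in a
subalgebra $\lie s\cong\lie{sl}(2,\R)$. This reduces $P$ to the normalizer
$N$ of $\lie s$ in $H$. Thus, for each conjugacy class of $\lie s$,
\begin{equation}\label{eq:N}
\parbox{0.82\textwidth}{the classes of bundles with a magical field are
the isomorphism classes of equivariant lifts of the orthonormal frame
bundle of $X$ along $N\to\Or(2)$.}
\end{equation}
Homotopies of magical fields are induced by paths of real gauge
transformations, so we may fix $e$ in its class.

\begin{prop}\label{prop:magical}
If $e$ is balanced, semistable pairs $(A,e)$ exist and lie in one path
component of $\cB$. If $e$ is unbalanced, all pairs $(A,e+\beta)$ with
$\dbar_Ae=0$ and $\beta\ne0$ are semistable. They form a non-empty path
connected set if $\deg\Lambda_e>b(\Lambda_e)$. If
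$\deg\Lambda_e=b(\Lambda_e)>0$, they form one such set for each homotopy
class of folded sections.
\end{prop}

\begin{proof}
Let $e$ be balanced. The $N$-connections which lift the Levi-Civita
connection correspond to the connections on the associated bundle with
group $N/\exp(i\R h)$. This group is compact, with complexified Lie
algebra $\lie c$. The bundle has a flat connection. For semisimple
$\lie c$ this follows from Proposition~\ref{prop:zero}. For
$\lie c=\lie{so}_2$ the curvature is exact, since $e$ is balanced. The
resulting pair is locally the uniformizing solution in $\lie s$, so it is
a solution.

The connections with $\dbar_Ae=0$ form an affine space. It lies in the
open part of $\cQ(h/2)$ where $C_0$ is everywhere onto, and there are no
barriers there. So Proposition~\ref{prop:hn} applies.

Let $e$ be unbalanced. The standard representation of $(A,e+\beta)$ is a
chain $L\to\ell\to\dots\to\ell^{-1}\to L^{-1}$. Its proper invariant
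subbundles are the tails, which have negative degree. So it is stable, and
the adjoint Higgs bundle is polystable. The choice of $A$ amounts to a
real holomorphic structure on $\Lambda_e$. Now apply
Lemmas~\ref{lem:regular} and \ref{lem:tube} in rank one.
\end{proof}

A \emph{magical filtration} of a Higgs bundle is a holomorphic filtration
of $\g$ with the following property. In each fibre it is the filtration
$\g_{\le k}$ by the eigenvalues of $h/2$, for a magical triple with
$\Phi\in e+\m_{\le0}$. The map
$\ad\Phi\colon\h/\h_{\le0}\to(\m/\m_{\le1})K$ is then bijective. By the
implicit function theorem, the filtration extends continuously to all
nearby Higgs bundles.

We use the Cayley correspondence \cite[Theorem~B]{cayley} for the adjoint
group on a connected Riemann surface. For each magical triple, the image
of the Cayley map is open and closed in the moduli space. By construction,
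the polystable Higgs bundles in it have a magical filtration. The image
contains the uniformizing solutions twisted by flat bundles for the
compact centralizer. For $\lie{so}(p,p+1)$ it also contains the stable
chains $e+\beta$ above, which are those of \cite{gothen,collier}.

\begin{lemma}\label{lem:unique}
A Higgs bundle has at most one magical filtration of each type.
\end{lemma}

\begin{proof}
Pass to a finite cover on which the structure group is connected. The
$\lie c$-invariant part of the $k$-th graded piece is $K^{-k}$ tensored
with a bundle with finite structure group. So, on any subbundle associated
to an $\h$-module on which $\lie c$ acts trivially, the filtration is the
Harder--Narasimhan filtration. This settles the principal type. In
Hermitian type, $h/2=\pm Z$ and the sign is fixed by $\deg\m^+<0$.

In orthogonal type, apply the remark to $\lie{so}_p\subset\h$. Its
filtration determines the line $\ell\subset\C^p$ of lowest weight. The
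flag spanned by $\ell,\Phi\ell,\dots,\Phi^{p-2}\ell$ then determines the
whole filtration.

In quaternionic type, $\h=\lie{sl}_2\oplus\h''$ with $\h''$ simple and
$\lie c\subset\h''$. The eigenvalues of $h/2$ are $0,\pm4$ on $\lie{sl}_2$
and $0,\pm2$ on $\h''$. The lowest eigenvalue on $\m$ is $-5$, and it is
simple. The remark determines the line $\h_{-4}$; let $u$ span it. We
claim that $(\ad[\Phi,u])^3(\lie{sl}_2)=\m_{-5}$. By weights, only the
leading term $e$ contributes, so we can compute in $G_2$. With $\alpha_1$
short, $[e,u]$ has root $-2\alpha_1-\alpha_2$, and three steps take
$3\alpha_1+\alpha_2$ to $-3\alpha_1-2\alpha_2$. This proves the claim. The
stabilizer of the line $\m_{-5}$ is $\h_{\le0}$, which is a maximal
parabolic in each factor and determines the filtration.
\end{proof}

\begin{proof}[Proof of the theorem]
Propositions~\ref{prop:zero}, \ref{prop:nontube}, \ref{prop:tube} and
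\ref{prop:magical}, with \eqref{eq:deg}, attach one component to each item
of the list.

Every component arises, by Proposition~\ref{prop:minima}. In its case
(ii), we have $\tau\le r\nu$ by \eqref{eq:mw}. In tube type we also have
$\deg\Lambda\ge b$, and $\deg\Lambda=0$ makes $\Phi$ a balanced magical
field. In its case (iv), we have $\deg\Lambda_e\ge b(\Lambda_e)$, and
$\deg\Lambda_e=0$ makes $\Phi$ a principal field.

It remains to separate the components. Consider a path component of $\cB$
attached to a special field of kind (a) or (c). Pull back to a connected
finite cover of $X$ on which the structure group is connected. The path
component maps into the image of the Cayley map, so its solutions have
magical filtrations of the given type. By openness and (F2), so do all its
pairs. By Lemma~\ref{lem:unique} these filtrations descend to $X$, are
real, and vary continuously. Splitting them with the metric turns the
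leading term of $\Phi$ into a magical field, whose homotopy class is
constant. This recovers the class of $e$.

In kind (c), the orthogonal complement of
$\ell,\Phi\ell,\dots,\Phi^{2p-2}\ell$ is a holomorphic copy of $W_0$,
which $\Phi$ maps to $\ell K$. The restriction of $\Phi$ to $L$ is
non-zero by semistability, and hence it is folded. This recovers the class
of $\beta$.

A principal filtration makes $\Phi$ a regular element of $\g$ at every
point. The pairs attached to non-principal special fields do not have this
property, so the two types give different components. If $\g_\R$ is not
Hermitian, the ordinary component contains a pair with $\Phi=0$, which has
no magical filtration. If $\g_\R$ is Hermitian, the numbers $\tau$ and $b$
distinguish between the ordinary component, kind (b), and kinds (a) and
(c).

Finally, in kind (b) we have $\tau=r\nu-b/2>(r-1)\nu$. This is the only
use of $b<2\nu$. By \eqref{eq:mw}, $\Delta(\Phi^+)\neq0$ for every pair in
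$\cB$. So $\Phi^+$ is always a special field of kind (b), and its homotopy
class is constant on path components.
\end{proof}

\subsection{Examples}

\begin{proof}[Proof of the corollary]
The bundles in question are classified by $d\in H^2(S;\Z_w)=\Z$, up to
sign. We have $r=2$, $\nu=k-2$ and $b=0$. So for $d<k-2$ there is only the
ordinary component. For $d=k-2$ we count magical fields. Note that
$H^1(S;\Z/2)$ has $2^k$ elements.

For $\SU(2,2)$, a bundle with a magical field is a real bundle $E$ of rank
two with a real isomorphism $(\det E)^2\cong K^2$. It is determined by the
class of $\det E\otimes K^{-1}$ in $H^1(S;\Z/2)$. This gives $2^k$
components.

For $\rSp(4,\R)$ we use \eqref{eq:N}. In principal type, $N\to\Or(2)$ is
the double cover $\Or(2)\to\Or(2)/\pm1$. Lifts exist exactly when
$\chi(S)$ is even, and there are then $2^k$ of them.

In Hermitian type, $N=(\Or(2)\times\Or(2))/\pm1$. A lift is an
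$\Or(2)$-bundle twisted by $(-1)^k$ round a puncture. It is classified by
its class $w_1\in H^1(S;\Z/2)$ and its twisted Euler number
$\varepsilon/2$, taken up to sign, where $\varepsilon\equiv k\bmod2$. If
$w_1\ne w_1(S)$, then $\varepsilon$ is defined modulo $4$. This gives two
classes for even $k$ and one for odd $k$. If $w_1=w_1(S)$, then
$\varepsilon$ is an integer and $\deg L=2|\varepsilon|$. The field is
special when $|\varepsilon|<2(k-2)$, which gives $k-2$ classes. The totals
are $2^k+2(2^k-1)+k-2$ for even $k$, and $(2^k-1)+k-2$ for odd $k$.
\end{proof}

\begin{rem}\label{rem:exotic}
Let $G=\mathrm{Aut}\,\lie{sp}(6,\R)$, and suppose that $X$ has at least
two ovals. Take a point $x_0$ on the first, and put $M=\mathcal O(x_0)$
and $E=\mathcal O\oplus\mathcal O\oplus M$. Define $P$ by
$\m^+K=S^2E^*\otimes M$. Then $\Lambda=M$, $b=1$ and $\tau=3\nu-\frac12$,
which is not maximal. By Lemma~\ref{lem:tube} there are special fields of
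kind (b) which are definite on the second oval, and others which are
indefinite there. Homotopies and automorphisms preserve this distinction.
Hence $\cM(P)$ is disconnected, although it contains no maximal
representation and no Cayley component.
\end{rem}

\end{document}
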